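\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\theenumi}{\roman{enumi}}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Mb}{\overline M}
\newcommand{\Mt}{\widetilde M}
\newcommand{\bH}{\mathbf H}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\se}{\mathsf e}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Far-field expansions on symmetric spaces]{Far-field expansions of the resolvent on symmetric spaces: all ranks, the spectrum and the threshold}
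\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mazzeo and Vasy showed that on $\mathrm{SL}(3,\RR)/\mathrm{SO}(3)$ the resolvent of the Laplacian, off the spectrum and applied to compactly supported data, is an explicit factor times a smooth function on a compactification with corners. We prove this for every symmetric space of noncompact type, for data of Schwartz type, and also on the spectrum, at its bottom, and on the adjacent nonphysical sheet. For compactly supported data a single exact formula covers all sheets and is uniform at the threshold. In rank at least two its domain of validity is maximal. The expansions persist under rapidly decaying perturbations.
\end{abstract}

\maketitle

\section{Introduction}

The Green function of a symmetric space of higher rank behaves differently inside a Weyl chamber and along its walls, and a complete description must pass smoothly between these regimes. Mazzeo and Vasy \cite{MV2} gave such a description for $\mathrm{SL}(3,\RR)/\mathrm{SO}(3)$. They constructed a manifold with corners $\Mt$ on which $(\Delta-\lambda)^{-1}f$, for $f$ compactly supported and $\lambda$ off the spectrum, is smooth after division by an explicit factor. They stated an extension to the spectrum without proof, and expected the result to hold more generally. In this paper we prove it for every symmetric space of noncompact type and determine how far in $\lambda$ it extends.

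We first recall the earlier work. Complete expansions were obtained for products of two asymptotically hyperbolic spaces in \cite{MV1}, and they are classical in rank one and for complex groups. In arbitrary rank, Anker and Ji \cite{AJ} proved sharp two-sided bounds and leading asymptotics for real $\lambda$ at or below the bottom of the spectrum. These underlie the description of the Martin compactification in \cite{GJT}. On the spectrum, Kaizuka \cite{Ka} found the leading term in the averaged sense of Agmon and H\"ormander. The analytic continuation of the resolvent is due to Mazzeo and Vasy \cite{MV3} and Strohmaier \cite{St}; see also \cite{HPP}. The paper \cite{MV3} compactifies the flat in all ranks, but leaves the asymptotics of the Green function aside. We know of no earlier expansion to all orders, uniform across the walls, on a general symmetric space.

We now state the results. Let $M=G/K$ be a symmetric space of noncompact type and rank $\ell$, with base point $o$, and put $r=\dist(o,\cdot)$. Let $d$ be the number of indivisible positive roots, let $\nu=\ell+2d\geq3$ be the pseudo-dimension, and let $\varphi_0$ be the ground spherical function. The spectrum of $\Delta$ is $[\lambda_0,\infty)$, and we write
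\[
\lambda=\lambda_0-\sigma^2 .
\]
For $\re\sigma>0$ the resolvent $R_\sigma=(\Delta-\lambda)^{-1}$ is convolution with a Green function $G_\sigma$. This continues to $\CC\setminus(-\infty,0]$ and has a limit at $\sigma=0$ (see \S\ref{ss:cont}), and we always put $R_\sigma f=f*G_\sigma$. The imaginary $\sigma$-axis gives the two boundary values on the spectrum.

The space $\Mt$ is obtained from the maximal Satake compactification by passing to logarithmic defining functions and blowing up all corners (\S\ref{ss:Mt}). Fix a smooth positive $K$-invariant function $x$ on $M$ equal to $1/r$ for $r\geq1$. It vanishes simply at every boundary hypersurface of $\Mt$. Each $q\in\partial\Mt$ has a direction $\omega(q)$, a unit vector in the closed positive chamber. The leading coefficients are given by a version of Helgason's Fourier transform,
\begin{align*}
\cF_\sigma f(q)&=\frac{C_M}{\bb(\sigma\omega(q))}\int_M\mathcal P_\sigma(q,z')f(z')\,dz',\\
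\mathcal P_\sigma(q,z')&=\lim_{z\to q}\frac{\varphi_0(z',z)}{\varphi_0(o,z)}\,e^{-\sigma(\dist(z',z)-\dist(o,z))}.
\end{align*}
Here $\bb$ is Harish-Chandra's $\bc$-function multiplied by the product of the indivisible positive roots, and $C_M>0$ is given in \eqref{eq:CM}.

For $\kappa\geq0$, let $\cC_\kappa$ consist of the smooth $f$ such that
\[
|\nabla^jVf|\leq C_{j,V,N}\,\varphi_0\,e^{-\kappa r}(1+r)^{-N}
\]
for all $j,N$ and all $V\in U(\mathfrak k)$, acting through Killing fields. It contains $C_c^\infty(M)$, and $\cC_0$ contains Harish-Chandra's Schwartz space.

\begin{thm}\label{thm:main}
If $\sigma\in\CC\setminus(-\infty,0]$ and $f\in\cC_{|\re\sigma|}$, then
\[
R_\sigma f=\varphi_0\,x^{(\nu-1)/2}e^{-\sigma/x}g,\qquad g\in C^\infty(\Mt),\qquad
g|_{\partial\Mt}=\frac1{2\sigma}\Big(\frac\sigma{2\pi}\Big)^{(\nu-1)/2}\cF_\sigma f .
\]
At the threshold, if $f\in\cC_0$, then
\[
R_0f=\varphi_0\,x^{\nu-2}g,\qquad g\in C^\infty(\Mt),\qquad
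g|_{\partial\Mt}=\frac{\Gamma(\nu/2-1)}{4\pi^{\nu/2}}\,\cF_0f .
\]
Both statements hold outside a compact set when $f$ is a compactly supported distribution. For $f=\delta_o$, the function $g$ vanishes nowhere on $\partial\Mt$.
\end{thm}

\begin{rem}
For $\mathrm{SL}(3,\RR)/\mathrm{SO}(3)$ we have $\nu=8$. By Lemma~\ref{lem:phi0}, $\varphi_0x^{7/2}$ is the factor $\rho_\sharp\rho^\sharp x^{1/2}$ of \cite{MV2} times defining functions of the two side faces. The expansion in \cite{MV2} is thus the case $\re\sigma>0$ with compactly supported $f$.

The exponential rate in the hypothesis is optimal when $\re\sigma\geq0$. Indeed, the Casimir operator preserves the class of functions in the conclusion (\S\ref{ss:phi0}), so the conclusion forces $f=O(\varphi_0e^{-r\re\sigma})$.
\end{rem}

The two formulas in Theorem~\ref{thm:main} involve different powers of $x$, and the next theorem describes the transition between them. Let
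\[
E_\sigma(r)=(2\pi)^{-\nu/2}(\sigma/r)^{\nu/2-1}K_{\nu/2-1}(\sigma r)
\]
be the Green function of $\Delta+\sigma^2$ on $\RR^\nu$. In terms of the root multiplicities, put
\[
\sigma_*=\min\big\{(\tfrac12m_\alpha+m_{2\alpha})|\alpha|:\ \alpha\text{ indivisible},\ m_\alpha+m_{2\alpha}\text{ odd}\big\},
\]
with $\sigma_*=\infty$ if there is no such root, and let $\cD=\CC\setminus[\sigma_*^2,\infty)$.

\begin{thm}\label{thm:bessel}
Let $f$ be a compactly supported distribution, and let $\mathcal O\subset\Mt$ be the complement of $\operatorname{supp}f\cup\{o\}$. There are holomorphic maps $A,B:\cD\to C^\infty(\mathcal O)$ such that
\begin{equation}\label{eq:bessel}
R_\sigma f=\varphi_0\big(A(\sigma^2)\,E_\sigma(r)+B(\sigma^2)\,\partial_rE_\sigma(r)\big)
\end{equation}
whenever $\sigma^2\in\cD$, at $\sigma=0$ and on every sheet of the continuation around $\sigma=0$. On $\partial\Mt$ we have $A(\sigma^2)-\sigma B(\sigma^2)=\cF_\sigma f$.

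If $\ell\geq2$ and $f=\delta_o$, the domain $\cD$ is maximal: the restriction of $(A,B)$ to $\partial\Mt$ is unbounded near every point of $[\sigma_*^2,\infty)$. Likewise, $g|_{\partial\Mt}$ in Theorem~\ref{thm:main} is unbounded for $\sigma$ near every point of $(-\infty,-\sigma_*]$.
\end{thm}

Thus $A$ and $B$ are holomorphic in $\lambda$ across the whole spectrum, including its endpoint. All the branching of the resolvent there is that of the free resolvent on $\RR^\nu$. For complex $G$ the known formula $G_\sigma=\varphi_0E_\sigma$ is the case $A=1$, $B=0$. In \S\ref{sec:pert} we extend the expansions to rapidly decaying perturbations of $\Delta$. We do not treat the limit $|\lambda|\to\infty$.

\bigskip
\noindent{\bf Overview of the argument}

\noindent In place of the parametrix of \cite{MV2} we use convergent expansions of spherical functions along the walls, which go back to Trombi and Varadarajan \cite{TV}. The partial Weyl sums involved are essentially the $\Theta$-hypergeometric functions of Pasquale \cite{Pa}. We need them for complex parameters, with their poles and growth controlled, and we derive this from Opdam's estimates \cite{Op}. As in \cite{AJ}, we then pass through the heat kernel and shift a contour. The outcome is an exact Gaussian integral for $G_\sigma$ near each boundary point, whose phase is nondegenerate even at the walls.

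No estimates are needed at the threshold. The coefficients $A$ and $B$ are Wronskians, single valued in $\sigma^2$, so Cauchy's formula controls them at $\sigma=0$. The shape of \eqref{eq:bessel} is modelled on uniform Bessel approximations for ordinary differential equations \cite{Ol}. Finally, data of noncompact support are handled by showing that a translation of length $T$ costs only a power of $T$ in each derivative on $\Mt$.

\medskip
The geometry is set up in \S2, and spherical functions are treated in \S3. In \S4 we expand the Green function. Theorem~\ref{thm:bessel} is proved in \S5, and Theorem~\ref{thm:main} is completed in \S6.

\section{Geometric preliminaries}

\subsection{Notation}
We follow \cite{He}. The group $G$ is connected and semisimple with finite center, and $\fa$ is a Cartan subspace, identified with its dual by the metric. We write $\Sigma\supset\Sigma^+\supset\Sigma^{++}$ for the roots, the positive roots and the indivisible positive roots. The simple roots are $\alpha_1,\dots,\alpha_\ell$, with dual basis $\gamma_1,\dots,\gamma_\ell$. The Weyl group is $W$, and $\lambda_0=|\rho|^2$. Put $\varpi=\prod_{\alpha\in\Sigma^{++}}\alpha$. The Cartan projection $H(z)\in\overline{\fa^+}$ is $1$-Lipschitz in $z$.

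A $K$-invariant function $u$ defines the kernel $u(ho,z)=u(h^{-1}z)$, and $f*u(z)=\int_Gf(ho)u(h^{-1}z)\,dh$. Here Haar measure induces the Riemannian volume.

For $I\subset\{1,\dots,\ell\}$, let $\fa_I$ be the span of the $\gamma_j$ with $j\notin I$, let $\fa^I$ be its orthogonal complement, and let $K_I=Z_K(\fa_I)$. The space $M_I=K_I\exp(\fa^I)o$ is symmetric. Its associated objects are denoted $\Sigma_I$, $W_I$, $d_I$, $\varpi_I$, $\bc_I$, $\varphi^I$ and so on. We put $\varpi^I=\varpi/\varpi_I$.

\subsection{The compactification $\Mb$}
We use the following result of Oshima \cite{Os}. The space $M$ is the interior of a compact manifold with corners $\Mb$, on which $G$ acts smoothly. It is covered by translates of the chart $\bar N\times[0,\infty)^\ell$, in which $\bar n\exp(H)o$ has coordinates $(\bar n,e^{-\alpha_1(H)},\dots,e^{-\alpha_\ell(H)})$. There is one boundary hypersurface for each simple root. The stratum lying on exactly those hypersurfaces with $j\notin I$ is the $G$-orbit $K\times_{K_I}M_I$.

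The closure of $\exp(\fa_I)M_I$ is, in this chart, a submanifold transversal to that stratum. Hence near a point of the stratum we have \emph{polar coordinates} $(k,m,\tau)$, where
\begin{equation}\label{eq:polar}
z=k\exp(Y)m,\qquad Y\in\fa_I,\quad m\in M_I,\quad Y_j=\alpha_j(Y),\quad \tau_j=e^{-Y_j}\quad(j\notin I).
\end{equation}
Here $k$ lies in a local transversal to $K_I$, $m$ is bounded and the $\tau_j$ are small. We write $Y=s\omega$ with $|\omega|=1$, so that $r^2=s^2+\dist(o,m)^2$.

Choose global defining functions $e^{-L_j}\leq e^{-1}$ for the hypersurfaces, and define $\bH:M\to\fa^+$ by $\alpha_j(\bH)=L_j$. The quotient of two defining functions of a hypersurface is smooth and positive. Therefore $\bH-H$ is smooth in Oshima's chart, $\bH-Y$ is smooth in polar coordinates, and $\bH(hz)-\bH(z)$ is smooth on $G\times\Mb$.

\subsection{The compactification $\Mt$}\label{ss:Mt}
Put $x_j=1/L_j$ and $x_{ij}=L_i/(L_i+L_j)$. Let $\Mt$ be the closure of the image of $M$ in $\Mb\times[0,1]^{\ell+\ell^2}$ under $z\mapsto(z,x_j,x_{ij})$.

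Over a polar chart, choose an ordering $j_1,\dots,j_n$ of the indices not in $I$, and put
\[
\varrho_1=1/Y_{j_1},\qquad \varrho_i=Y_{j_{i-1}}/Y_{j_i}\quad(2\leq i\leq n).
\]
The regions where all $\varrho_i<2$ cover the chart. In each of them $z$, $x_j$, $x_{ij}$ are smooth functions of $(k,m,\varrho)$, and conversely. So $\Mt$ is a manifold with corners with these local coordinates, and its smooth functions are the smooth functions of $(z,x_j,x_{ij})$. These are the standard projective coordinates on the blow-up of all corners of the logarithmic structure. In particular $\Mt$ is the space of \cite{MV2} when $G=\mathrm{SL}(3,\RR)$.

\begin{lemma}\label{lem:geom}
\begin{enumerate}
\item The maps $\bH/|\bH|$ and, in polar coordinates, $\omega$ are smooth on $\Mt$. They have the same boundary value $\omega(q)$.
\item Each of $x$, $1/|\bH|$ and $1/s$ is locally $\varrho_1\cdots\varrho_n$ times a positive smooth function. For $\alpha\in\Sigma^+$, $1/\alpha(\bH)$ is locally a monomial in $\varrho$ times a positive smooth function.
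\item The differences of $1/x$, $|\bH|$ and $s$ are smooth.
\item $G$ acts smoothly on $\Mt$, preserving $\omega(q)$. The functions $|\bH(hz)|-|\bH(z)|$ and $\log\big(\alpha(\bH(hz))/\alpha(\bH(z))\big)$, $\alpha\in\Sigma^+$, are smooth on $G\times\Mt$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $1/Y_{j_i}=\varrho_1\cdots\varrho_i$, and $Y/Y_{j_n}$ is a nowhere vanishing polynomial in $\varrho$. This gives (i) and (ii). If $\bH'=\bH+\eta$, then
\begin{equation}\label{eq:change}
\begin{gathered}
\theta_j:=\frac{L_j'}{L_j}=1+x_j\alpha_j(\eta),\qquad x_j'=\frac{x_j}{\theta_j},\qquad
x_{ij}'=\frac{\theta_ix_{ij}}{\theta_ix_{ij}+\theta_j(1-x_{ij})},\\
|\bH'|-|\bH|=\frac{\ip{2\bH/|\bH|+\eta/|\bH|}{\eta}}{1+\big|\bH/|\bH|+\eta/|\bH|\big|}.
\end{gathered}
\end{equation}
Taking $\eta=\bH(hz)-\bH(z)$ gives (iv). For (iii), use the last formula with $\bH'=Y$, together with $r-s=\dist(o,m)^2/(r+s)$.
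\end{proof}

The boundary hypersurfaces of $\Mt$ correspond to the proper subsets $I$. Near an interior point of the one labelled $I$, we may use $(k,m,\omega,1/s)$ as coordinates, where $\alpha_j(\omega)>0$ for all $j\notin I$. The curves obtained by fixing $(k,m,\omega)$ and letting $s\to\infty$ will be called \emph{rays}.

\begin{lemma}\label{lem:div}
If $x^Nu$ is smooth near $\partial\Mt$ for some integer $N\geq0$, and $u$ is bounded on each ray, then $u$ is smooth near $\partial\Mt$.
\end{lemma}

\begin{proof}
The function $x^Nu$ vanishes to order $N$ on the interior of each hypersurface, hence on the whole hypersurface. By Taylor's theorem it is divisible by $(\varrho_1\cdots\varrho_n)^N$.
\end{proof}

This division is a continuous linear operation, so it preserves holomorphic dependence on parameters.

\section{Spherical functions near the walls}

\subsection{Known results}\label{ss:known}
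We index the spherical functions by $\zeta\in\fa_\CC$, so that $\Delta\varphi_\zeta=(\lambda_0-\ip\zeta\zeta)\varphi_\zeta$. Put $\zeta_\alpha=\ip\zeta\alpha/|\alpha|^2$. For generic $\zeta$ and $H\in\fa^+$,
\[
\varphi_\zeta(H)=\sum_{w\in W}\bc(w\zeta)\Phi_{w\zeta}(H),\qquad
\Phi_\zeta(H)=e^{\ip{\zeta-\rho}H}\sum_{\mu\in\sum\mathbb N_0\alpha_j}\Gamma_\mu(\zeta)e^{-2\mu(H)};
\]
see \cite[Ch.~IV]{He}. The series converges for $\re H\in\fa^+$. It is meromorphic in $\zeta$, with poles only where $\zeta_\alpha\in\{1,2,\dots\}$ for some $\alpha\in\Sigma^{++}$ (\cite[Part~I, \S4.2]{HS}, \cite[Theorem~1.2]{NPP}). By their recursion, the $\Gamma_\mu$ with $\mu\in\fa^I$ are the corresponding coefficients for $M_I$.

The Gindikin--Karpelevich formula reads
\begin{equation}\label{eq:GK}
\bc(\zeta)=c_0\prod_{\alpha\in\Sigma^{++}}\frac{2^{-\zeta_\alpha}\Gamma(\zeta_\alpha)}
{\Gamma\big(\frac12(\frac12m_\alpha+1+\zeta_\alpha)\big)\Gamma\big(\frac12(\frac12m_\alpha+m_{2\alpha}+\zeta_\alpha)\big)},\qquad \bc(\rho)=1.
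\end{equation}
Put $\bb=\varpi\bc$ and $P(\zeta)=1/(\bc(\zeta)\bc(-\zeta))$. The function $\bb$ is holomorphic and nonzero as long as no $\zeta_\alpha$, $\alpha\in\Sigma^{++}$, lies in $-\frac12\{1,2,\dots\}$. The function $P$ is $W$-invariant. It is a polynomial times a product of tangents and cotangents of real multiples of the $\zeta_\alpha$.

Recall that $m_{2\alpha}\neq0$ forces $m_\alpha$ to be even and $m_{2\alpha}$ to be odd. It follows that the $\alpha$-factor of $1/\bb$ has poles exactly when $m_\alpha+m_{2\alpha}$ is odd, the first being at $\zeta_\alpha=-(\frac12m_\alpha+m_{2\alpha})$. Hence all poles of $P$ lie on hyperplanes $\ip\zeta\alpha=\pm a|\alpha|$ with $a\geq\sigma_*$.

Define $v>0$ by $\int_Mu=v\int_{\fa^+}u\prod_{\alpha\in\Sigma^+}(2\sinh\alpha)^{m_\alpha}$ for $K$-invariant $u$. By spherical inversion, $\psi(\Delta-\lambda_0)$ is convolution with
\begin{equation}\label{eq:inv}
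\frac1{(2\pi)^\ell v|W|}\int_\fa\psi(|\xi|^2)P(i\xi)\varphi_{-i\xi}\,d\xi .
\end{equation}
We also use Anker's estimate \cite{An}:
\begin{equation}\label{eq:anker}
\varphi_0(H)\asymp e^{-\rho(H)}\prod_{\alpha\in\Sigma^{++}}(1+\alpha(H)),\qquad H\in\overline{\fa^+}.
\end{equation}

Finally we quote \cite[Theorem~3.15 and Proposition~6.1]{Op}. There is a function $\Psi_\zeta(H)$, entire in $\zeta$ and holomorphic for $H$ in a tube around $\fa$, with the following properties. First, $\varphi_\zeta(H)=|W|^{-1}\sum_w\Psi_\zeta(wH)$. Second, $|\Psi_\zeta(H)|\leq Ce^{C|\zeta|}$ locally uniformly in $H$. Third, with $w_\alpha$ the reflection in $\alpha$,
\begin{equation}\label{eq:cher}
\partial_\xi\Psi_\zeta(H)=\ip{\zeta+\rho}\xi\Psi_\zeta(H)-\sum_{\alpha\in\Sigma^+}m_\alpha\alpha(\xi)\frac{\Psi_\zeta(H)-\Psi_\zeta(w_\alpha H)}{1-e^{-2\alpha(H)}} .
\end{equation}

\subsection{Expansion along a stratum}
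Put $Q_\zeta=\Phi_{-\zeta}/\bc(\zeta)$, so that
\begin{equation}\label{eq:PQ}
P(\zeta)\varphi_{-\zeta}=\sum_{w\in W}Q_{w\zeta}.
\end{equation}
We separate these terms by imaginary translations. For $\gamma\in\sum\mathbb Z\gamma_j$, let $T_\gamma u(H)=e^{i\pi\rho(\gamma)}u(H+i\pi\gamma)$. Then $T_\gamma Q_\zeta=e^{-i\pi\ip\zeta\gamma}Q_\zeta$.

\begin{lemma}\label{lem:poles}
The poles of $Q_\zeta/\varpi(\zeta)$ lie on hyperplanes $\ip\zeta\alpha=-a|\alpha|$ with $\alpha\in\Sigma^+$ and $a\geq\sigma_*$.
\end{lemma}

\begin{proof}
By \S\ref{ss:known}, the poles of $\Phi_{-\zeta}/\bb(\zeta)$ lie on a locally finite family of hyperplanes $\zeta_\alpha=-c$, with $\alpha\in\Sigma^{++}$ and $c>0$. Let $\Pi$ be one of these which is not a pole of $P$, and let $\zeta^0$ be a generic point of $\Pi$. Then the sum in \eqref{eq:PQ} is regular at $\zeta^0$.

If $w\notin\{1,w_\alpha\}$, the map $w-1$ is not constant on $\Pi$. So $\ip{w\zeta^0-\zeta^0}{\gamma_w}\notin2\mathbb Z$ for some $\gamma_w\in\{\gamma_1,\dots,\gamma_\ell\}$. Apply $\prod_{w\neq1,w_\alpha}(T_{\gamma_w}-e^{-i\pi\ip{w\zeta}{\gamma_w}})$ to the sum. We find that $D_1(\zeta)Q_\zeta+D_2(\zeta)Q_{w_\alpha\zeta}$ is regular at $\zeta^0$, where $D_1,D_2$ are entire and $D_1(\zeta^0)\neq0$. The term $Q_{w_\alpha\zeta}$ is regular there, since $w_\alpha\Pi=\{\zeta_\alpha=c\}$ is not in the family. Hence so is $Q_\zeta$, and $\Pi$ is not a pole.
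\end{proof}

Fix a proper subset $I$. For $\delta\geq0$, let $\Omega(\delta)$ be the set of $\zeta$ such that $\ip\zeta\alpha/|\alpha|$ has distance greater than $\delta$ from $(-\infty,-\sigma_*]$ for all $\alpha\in\Sigma^+\cup\Sigma_I$. Put $\Omega=\Omega(0)$.

\begin{prop}\label{prop:F}
For $m$ in a given ball of $M_I$ and $\tau$ small, there is a smooth function $F(\zeta,m,\tau)$, holomorphic in $\zeta\in\Omega$, with the following properties.
\begin{enumerate}
\item If $W\zeta\subset\Omega$, then in the coordinates \eqref{eq:polar}
\[
P(\zeta)\varphi_{-\zeta}(z)=e^{-\rho(Y)}\sum_{w\in W}e^{-\ip{w\zeta}Y}F(w\zeta,m,\tau).
\]
\item $F/\varpi(\zeta)$ is also smooth and holomorphic in $\zeta$, and
\[
F(\zeta,m,0)=\frac{\varpi_I(-\zeta)\varpi(\zeta)}{|W_I|\,\bb_I(-\zeta)\bb(\zeta)}\,\varphi^I_{-\zeta}(m).
\]
\item There is $b>0$ such that every derivative of $F$ is $O(e^{b|\zeta|})$ on $\Omega(\delta)$, for each $\delta>0$.
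\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal U$ be a thin convex $W_I$-invariant complex neighbourhood of a large ball in $\fa^I$. Let $\mathcal U^+$ be the part where $\re\alpha_i>0$ for all $i\in I$. Let $\mathcal T\subset(\fa_I)_\CC$ be the tube where $\re Y_j>L$ for all $j\notin I$. We take $L$ so large that $\re\alpha(Y+Z)\geq1$ on $\mathcal T\times\mathcal U$ for all $\alpha\in\Sigma^+\setminus\Sigma_I$.

We first continue $\varphi_\zeta(Y+Z)$ to $\mathcal T\times\mathcal U$. By \eqref{eq:cher}, the vector $\big(\Psi_\zeta(w(Y+Z))\big)_{w\in W}$ satisfies a first order linear system in $Y$, with coefficients affine in $\zeta$. Roots in $\Sigma_I$ vanish on $\fa_I$, so the only denominators are $1-e^{-2\beta(Y+Z)}$ with $\beta\notin\Sigma_I$. These do not vanish on $\mathcal T\times\mathcal U$. Solve the system along segments from a fixed real point of $\mathcal T$. This gives a holomorphic continuation, $W_I$-invariant in $Z$ and entire in $\zeta$. By Gronwall's inequality it is $O(e^{C|\zeta|})$, locally uniformly in $(Y,Z)$. The identity \eqref{eq:PQ} persists on $\mathcal T\times\mathcal U^+$.

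For $Z\in\mathcal U^+$ define
\[
F=|W_I|^{-1}e^{\ip{\zeta+\rho}Y}\sum_{w\in W_I}Q_{w\zeta}(Y+Z).
\]
This is a convergent power series in $\tau$. By Lemma~\ref{lem:poles}, $F/\varpi$ is holomorphic in $\Omega$. The vector $\gamma=\sum_{j\notin I}\gamma_j$ has stabilizer $W_I$, so \eqref{eq:PQ} gives
\begin{multline*}
|W_I|\prod_{\gamma'}\big(e^{-i\pi\ip\zeta\gamma}-e^{-i\pi\ip\zeta{\gamma'}}\big)\,F\\
=P(\zeta)\,e^{\ip{\zeta+\rho}Y}\prod_{\gamma'}\big(T_\gamma-e^{-i\pi\ip\zeta{\gamma'}}\big)\varphi_{-\zeta}(Y+Z),
\end{multline*}
where $\gamma'$ runs over $W\gamma\setminus\{\gamma\}$. Thus $F=F_1/D(\zeta)$. Here $D$ is a finite product of sines of nonconstant real affine functions of $\zeta$. The numerator $F_1$ is holomorphic on all of $\fa_\CC\times\mathcal T\times\mathcal U$, $W_I$-invariant in $Z$, and locally uniformly $O(e^{C|\zeta|})$.

For $Z\in\mathcal U^+$, the function $F_1$ has three further properties. It is $2\pi i$-periodic in each $Y_j$. Its Laurent series in $\tau$ has no negative powers. And it vanishes along each hyperplane of $\{D\varpi=0\}\cap\Omega$ to at least the order of $D\varpi$. By the identity theorem all three hold for every $Z\in\mathcal U$. So $F/\varpi$ is holomorphic on the product of $\Omega$, $\mathcal U$ and a polydisc in $\tau$. By the maximum principle, the bound on $F_1$ holds uniformly on a smaller polydisc.

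To bound $F$, choose $\xi\in\fa$ along which none of the factors of $D$ is constant. On a small disc $\{\zeta+t\xi:|t|\leq\delta'\}$ the number of zeros of $D$ is bounded independently of $\zeta$. Hence the disc contains a concentric circle on which $|D|\geq c(\delta')>0$. The maximum principle on that circle, followed by Cauchy's estimates, gives (iii) in the variables $(\zeta,Z,\tau)$.

Restriction from smooth $K_I$-invariant functions on $M_I$ to smooth $W_I$-invariant functions on $\fa^I$ is an isomorphism of Fr\'echet spaces \cite{Da}. So, after a cutoff in $Z$, we may regard $F$ as a function of $m$, with the same regularity and bounds. Statement (i) is \eqref{eq:PQ}, continued from $\mathcal U^+$.

Finally, $F|_{\tau=0}=|W_I|^{-1}\sum_{w\in W_I}\Phi^I_{-w\zeta}/\bc(w\zeta)$. By \eqref{eq:GK}, $\bc(\zeta)\bc_I(-\zeta)$ is $W_I$-invariant. The sum therefore equals $\varphi^I_{-\zeta}/(\bc(\zeta)\bc_I(-\zeta))$, which gives (ii).
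\end{proof}

\subsection{The ground spherical function}\label{ss:phi0}
Put
\begin{equation}\label{eq:CM}
C_I=\frac{\varpi_I(\partial)\varpi_I}{|W_I|\,\bb_I(0)},\qquad
C_*=\frac{\varpi(\partial)\varpi}{|W|\,\bb(0)},\qquad C_M=\frac{(2\pi)^dC_*}{v}.
\end{equation}

\begin{lemma}\label{lem:phi0}
The function $\varphi_0$ equals $e^{-\rho(\bH)}\varpi(\bH)$ times a positive smooth function on $\Mt$. Along a ray,
\begin{equation}\label{eq:phi0}
\varphi_0\sim(C_I/C_*)\,e^{-\rho(Y)}\varpi^I(Y)\,\varphi_0^I(m).
\end{equation}
\end{lemma}

\begin{proof}
Divide Proposition~\ref{prop:F}(i) by $\varpi(\zeta)$ and apply $\varpi(-\partial_\zeta)$ at $\zeta=0$. All terms on the right contribute equally, so
\[
\frac{\varpi(\partial)\varpi}{\bb(0)^2}\,\varphi_0=|W|\,e^{-\rho(Y)}\,\varpi^I(Y-\partial_\zeta)\,\varpi_I(-\partial_\zeta)(F/\varpi)\big|_{\zeta=0}.
\]
Thus $e^{\rho(Y)}\varphi_0$ is a polynomial in $Y$ with coefficients smooth in $(m,\tau)$. Its top degree part, computed from Proposition~\ref{prop:F}(ii), gives \eqref{eq:phi0}.

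By Lemma~\ref{lem:geom}, $u=\varphi_0e^{\rho(\bH)}/\varpi(\bH)$ becomes smooth after multiplication by a power of $x$. By \eqref{eq:anker} it is bounded above and below. Now apply Lemma~\ref{lem:div}.
\end{proof}

Consider any weight $\se=\varphi_0x^ae^{-\sigma/x}$, with $a\in\RR$ and $\sigma\in\CC$. Lemmas~\ref{lem:geom} and \ref{lem:phi0} show that
\begin{equation}\label{eq:cocycle}
\se(h^{-1}z)/\se(z)\in C^\infty(G\times\Mt).
\end{equation}
In particular, the limit defining $\mathcal P_\sigma(q,ho)$ exists and is the boundary value of \eqref{eq:cocycle}. We write $\se_\sigma$ for the weight with $a=(\nu-1)/2$.

\section{The Green function}

\subsection{Continuation}\label{ss:cont}
We recall the continuation of \cite{St} in the form we need. Let $S$ be the unit sphere of $\fa$, and define the spectral density
\[
J_{\sigma^2}=\frac{(-\sigma^2)^{-d}}{(2\pi)^\ell v|W|}\int_SP(\sigma\theta)\varphi_{-\sigma\theta}\,d\theta .
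\]
The right side is even in $\sigma$, and $\varpi^2$ divides $P$. So $J_\mu$ is holomorphic in $\mu\in\cD$. By \eqref{eq:inv}, as distributions,
\[
G_\sigma=\frac12\int_0^\infty\frac{J_{-t}\,t^{\nu/2-1}}{t+\sigma^2}\,dt,\qquad\re\sigma>0 .
\]
On an interval $[0,T]$, write $J_{-t}=(J_{-t}-J_{\sigma^2})+J_{\sigma^2}$ and integrate the last term explicitly. Since $T$ is arbitrary, we obtain
\begin{equation}\label{eq:split}
G_\sigma=\chi(\sigma)J_{\sigma^2}+U_{\sigma^2},
\end{equation}
with $U_\mu$ holomorphic in $\cD$. Here $\chi(\sigma)$ is a nonzero constant times $\sigma^{\nu-2}$ if $\nu$ is odd, and times $\sigma^{\nu-2}\log\sigma$ if $\nu$ is even.

Since $(\Delta-\lambda_0+\mu)U_\mu=\delta_o$, the family $U_\mu$ is holomorphic with values in $C^\infty(M\setminus\{o\})$. Formula \eqref{eq:split} defines $G_\sigma$ on every sheet over $\sigma^2\in\cD$, and $G_0=U_0$. Together with the half-plane $\re\sigma>0$, this covers $\CC\setminus(-\infty,0]$.

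\subsection{An integral formula}
We work in polar coordinates and suppress $(m,\tau)$ from $F$.

\begin{prop}\label{prop:int}
For $\sigma$ in a neighbourhood $\mathcal N$ of $\{\re\sigma\geq0,\ \sigma\neq0\}$ and $s$ large,
\begin{equation}\label{eq:int}
\begin{gathered}
G_\sigma(z)=\frac{e^{-\rho(Y)-\sigma s}}{(2\pi)^{\ell-1}v}\int_{\omega^\perp}e^{-s|y|^2}(2\sigma+|y|^2)^{(\ell-3)/2}F(\zeta(y))\,dy,\\
\zeta(y)=(\sigma+|y|^2)\,\omega+i(2\sigma+|y|^2)^{1/2}y .
\end{gathered}
\end{equation}
Moreover $\zeta(y)\in\Omega(\delta)$ for a fixed $\delta>0$.
\end{prop}

For $\ell=1$ the integral means evaluation at $y=0$.

\begin{proof}
First let $\sigma>0$. Then $G_\sigma=\int_0^\infty e^{-\sigma^2t}k_t\,dt$, where $k_t$ is the kernel of $e^{-t(\Delta-\lambda_0)}$. Insert Proposition~\ref{prop:F}(i) into \eqref{eq:inv}, and write $i\xi=p\omega+i\eta$ with $\eta\in\omega^\perp$. This gives
\[
k_t=\frac{e^{-\rho(Y)}}{(2\pi)^{\ell-1}v}\int_{\omega^\perp}e^{-t|\eta|^2}j(t,\eta)\,d\eta,\qquad
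j(t,\eta)=\frac1{2\pi i}\int_{i\RR}e^{tp^2-sp}F(p\omega+i\eta)\,dp .
\]
We have $\ip\omega\alpha\geq0$ for all $\alpha\in\Sigma^+\cup\Sigma_I$. So $F(p\omega+i\eta)$ is holomorphic in $\re p\geq0$ and is $O(e^{b|p|+b|\eta|})$ there. Moving the contour to $\re p=s/2t$ gives
\[
|j(t,\eta)|\leq Ct^{-1/2}e^{b|\eta|}e^{-(s^2-2bs-2b^2)/4t}.
\]
Hence, for large $s$, the integral over $(t,\eta)$ converges absolutely, and we may integrate in $t$ first.

For fixed $\eta$, deform the $p$-contour to the two half-lines $\arg p=\pm\pi/3$. On them $\re p^2\leq0$, and $e^{-sp}F$ decays exponentially. Put $p_0=(\sigma^2+|\eta|^2)^{1/2}$. Integrating in $t$ and closing the contour to the right, we get
\[
\int_0^\infty e^{-tp_0^2}j(t,\eta)\,dt=\frac1{2\pi i}\int\frac{e^{-sp}F(p\omega+i\eta)}{p_0^2-p^2}\,dp=\frac{e^{-sp_0}}{2p_0}F(p_0\omega+i\eta).
\]
Now substitute $\eta=(2\sigma+|y|^2)^{1/2}y$. Then $p_0=\sigma+|y|^2$ and $d\eta=2p_0(2\sigma+|y|^2)^{(\ell-3)/2}dy$, which proves \eqref{eq:int} for $\sigma>0$.

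Next let $\re\sigma\geq0$, $\sigma\neq0$, and put $\vartheta=\frac12\arg(2\sigma+|y|^2)\in[-\frac\pi4,\frac\pi4]$. The argument of $\sigma+|y|^2$ has the same sign as $\vartheta$ and is at most $\pi/2$ in absolute value. So for $\alpha\in\Sigma^+\cup\Sigma_I$,
\[
\re\big(e^{-i\vartheta}\ip{\zeta(y)}\alpha\big)=\ip\omega\alpha\,\re\big(e^{-i\vartheta}(\sigma+|y|^2)\big)\geq0 .
\]
Thus $\ip{\zeta(y)}\alpha$ lies in the sector $|\arg|\leq3\pi/4$, whose distance from $(-\infty,-\sigma_*]$ is $\sigma_*/\sqrt2$. Since $\partial_\sigma\zeta(y)$ is bounded uniformly in $y$, locally in $\sigma$, we have $\zeta(y)\in\Omega(\delta)$ for $\sigma$ in a neighbourhood. Also $|\zeta(y)|\leq2|\sigma|+2|y|^2$. So for $s>2b$ both sides of \eqref{eq:int} are holomorphic there, and they agree.
\end{proof}

\subsection{Asymptotics}
We use Laplace's method in the following form. Let $a(y)$ be a smooth function on $\RR^{\ell-1}$, depending on parameters, all of whose derivatives are $O(e^{b'|y|^2})$ for a fixed $b'$. If $\re c>0$, then
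\begin{equation}\label{eq:lap}
s^{(\ell-1)/2}\int e^{-cs|y|^2}a(y)\,dy=\int e^{-c|y|^2}a(s^{-1/2}y)\,dy
\end{equation}
is a smooth even function of $s^{-1/2}$ near $0$. It is therefore a smooth function of $1/s$ and of the parameters.

\begin{prop}\label{prop:green}
\begin{enumerate}
\item For $\sigma\in\mathcal N$, the quotient $G_\sigma/\se_\sigma$ is smooth on $\Mt\setminus\{o\}$ and holomorphic in $\sigma$. Its value at $q\in\partial\Mt$ is
\[
\frac1{2\sigma}\Big(\frac\sigma{2\pi}\Big)^{(\nu-1)/2}\frac{C_M}{\bb(\sigma\omega(q))}.
\]
\item For $\re\sigma>0$ and $\sigma^2\in\cD$, the quotient $J_{\sigma^2}/\se_{-\sigma}$ is smooth on $\Mt$ and holomorphic in $\sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Use a local orthonormal frame of $\omega^\perp$ in \eqref{eq:int}. By \eqref{eq:lap} and Proposition~\ref{prop:F}(iii), $s^{(\ell-1)/2}e^{\rho(Y)+\sigma s}G_\sigma$ is a smooth function of $(m,\tau,\omega,1/s)$. It is therefore smooth on $\Mt$. By Lemmas~\ref{lem:geom} and \ref{lem:phi0}, $x^NG_\sigma/\se_\sigma$ is smooth near $\partial\Mt$ for some $N$. By Lemma~\ref{lem:div}, it remains to find the limit along rays.

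On a ray $\tau$ is exponentially small in $s$, so we may replace $F$ by its value at $\tau=0$. The roots in $\Sigma_I$ vanish on $\omega$, so
\[
\varpi_I(-\zeta(y))\,\varpi_I(\zeta(y))=(2\sigma+|y|^2)^{d_I}\varpi_I(y)^2 .
\]
Since $\varpi_I$ is harmonic and homogeneous,
\[
\int_{\omega^\perp}e^{-s|y|^2}\varpi_I(y)^2\,dy=(\pi/s)^{(\ell-1)/2}(2s)^{-d_I}\,\varpi_I(\partial)\varpi_I .
\]
The remaining factors in Proposition~\ref{prop:F}(ii) may be evaluated at $y=0$ to leading order. There $\varpi^I(\sigma\omega)=(\sigma/s)^{d-d_I}\varpi^I(Y)$, and we obtain
\[
G_\sigma\sim\frac{C_I}{2\sigma v}\Big(\frac\sigma{2\pi s}\Big)^{(\ell-1)/2}\Big(\frac\sigma s\Big)^{d}\,
\frac{e^{-\sigma s-\rho(Y)}\varpi^I(Y)\,\varphi_0^I(m)}{\bb(\sigma\omega)} .
\]
Divide by \eqref{eq:phi0} and use $r-s\to0$. This gives the stated value at the ends of rays, and hence on all of $\partial\Mt$ by continuity.

(ii) By Proposition~\ref{prop:F}(i), $J_{\sigma^2}$ is a constant multiple of
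\[
\sigma^{-2d}e^{-\rho(Y)}\int_Se^{\sigma s\ip\theta\omega}F(-\sigma\theta)\,d\theta .
\]
The part of $S$ away from $\omega$ contributes a term exponentially smaller than $e^{\sigma s}$, with all its derivatives. Near $\omega$, put $\theta=(1-|y|^2)\omega+(2-|y|^2)^{1/2}y$ with $y\in\omega^\perp$, and apply \eqref{eq:lap} with $c=\sigma$. As before, $x^NJ_{\sigma^2}/\se_{-\sigma}$ is smooth for some $N$.

At $\tau=0$ the amplitude is $O(|y|^{2d_I})$. So on a ray $J_{\sigma^2}=O(e^{s\re\sigma-\rho(Y)}s^{-(\ell-1)/2-d_I})$. By \eqref{eq:phi0} this is $O(|\se_{-\sigma}|)$, and Lemma~\ref{lem:div} applies.
\end{proof}

By \eqref{eq:cocycle}, the quotient $G_\sigma(h^{-1}z)/\se_\sigma(z)$ is smooth on $G\times\Mt$ away from $z=ho$. We pair it with a compactly supported distribution $f$ and use the $G$-invariance of $\omega(q)$. This proves the first formula of Theorem~\ref{thm:main} for such $f$ and $\sigma\in\mathcal N$, with $g$ holomorphic in $\sigma$. In the same way, $(f*J_{\sigma^2})/\se_{-\sigma}$ is smooth on $\Mt$ and holomorphic in $\sigma$ in the range of (ii).

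\section{The threshold and the nonphysical sheets}

\begin{proof}[Proof of Theorem~\ref{thm:bessel}]
The computation of \S\ref{ss:cont}, carried out on $\RR^\nu$, gives
\[
E_\sigma=\chi(\sigma)J^0_{\sigma^2}+U^0_{\sigma^2},\qquad
J^0_{\sigma^2}(r)=(2\pi)^{-\nu}\int_{S^{\nu-1}}e^{\sigma r\theta_1}\,d\theta .
\]
The function $\chi$ is the same as in \eqref{eq:split}, and $J^0_\mu$, $U^0_\mu$ are entire in $\mu$. Since $U^0_\mu$ is a fundamental solution, Green's formula gives
\begin{equation}\label{eq:wr}
J^0_\mu\,\partial_rU^0_\mu-U^0_\mu\,\partial_rJ^0_\mu=-(2\pi)^{-\nu}r^{1-\nu}.
\end{equation}
Hence the linear system
\begin{equation}\label{eq:AB}
f*J_\mu=\varphi_0\,(AJ^0_\mu+B\,\partial_rJ^0_\mu),\qquad
f*U_\mu=\varphi_0\,(AU^0_\mu+B\,\partial_rU^0_\mu)
\end{equation}
has a unique solution $(A,B)$. It is holomorphic in $\mu\in\cD$ with values in $C^\infty(\mathcal O\cap M)$. Together with \eqref{eq:split}, this proves \eqref{eq:bessel} on all sheets. We must show that $A$ and $B$ are smooth up to $\partial\Mt$.

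We use the classical expansions of Bessel functions \cite{Ol}. The functions $E_\sigma$ and $\partial_rE_\sigma$ are $r^{-(\nu-1)/2}e^{-\sigma r}$ times smooth functions of $1/r$, holomorphic in $\sigma\in\CC\setminus(-\infty,0]$. Moreover
\begin{equation}\label{eq:hankel}
E_\sigma\sim\frac1{2\sigma}\Big(\frac\sigma{2\pi r}\Big)^{(\nu-1)/2}e^{-\sigma r},\qquad \partial_rE_\sigma\sim-\sigma E_\sigma .
\end{equation}
For $\re\sigma>0$, the functions $J^0_{\sigma^2}$ and $\partial_rJ^0_{\sigma^2}$ have the same structure with $e^{\sigma r}$ in place of $e^{-\sigma r}$.

Suppose first that $\mu=\sigma^2\in\cD\setminus(-\infty,0]$, with $\re\sigma>0$. Solve for $A$ and $B$ from \eqref{eq:bessel} and the first equation in \eqref{eq:AB}. By \eqref{eq:wr},
\begin{align*}
A&=(2\pi)^\nu r^{\nu-1}\varphi_0^{-1}\big(R_\sigma f\cdot\partial_rJ^0_\mu-(f*J_\mu)\,\partial_rE_\sigma\big),\\
B&=(2\pi)^\nu r^{\nu-1}\varphi_0^{-1}\big((f*J_\mu)\,E_\sigma-R_\sigma f\cdot J^0_\mu\big).
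\end{align*}
In each product the exponentials and the powers of $r$ cancel. By \S4, $A$ and $B$ are holomorphic here with values in $C^\infty(\mathcal O)$.

Suppose next that $\mu$ is near a point of $(-\infty,0)$. Then both square roots $\pm\sigma$ lie in $\mathcal N$, and we solve for $A$ and $B$ from \eqref{eq:bessel} at $\sigma$ and at $-\sigma$. By \eqref{eq:wr}, the determinant is a nonzero constant times $(\chi(\sigma)-\chi(-\sigma))r^{1-\nu}$, and $\chi(\sigma)\neq\chi(-\sigma)$. The same cancellation occurs.

So $A$ and $B$ are holomorphic from $\cD\setminus\{0\}$ to $C^\infty(\mathcal O)$. At each point of $\mathcal O\cap M$ they are holomorphic at $\mu=0$ as well. They therefore equal their Cauchy integrals over a small circle about $0$, and these are holomorphic with values in $C^\infty(\mathcal O)$.

For small $\sigma>0$, comparison of \eqref{eq:bessel} and \eqref{eq:hankel} with \S4 gives $A-\sigma B=\cF_\sigma f$ on $\partial\Mt$. Both sides are holomorphic on the connected set $\{\sigma:\sigma^2\in\cD\}$, so the identity holds there.

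It remains to prove maximality. Let $\ell\geq2$ and $f=\delta_o$, so that $\cF_\sigma f(q)=C_M/\bb(\sigma\omega(q))$. Let $\alpha$ attain the minimum defining $\sigma_*$, and consider the real hyperplane $\ip\xi\alpha=\sigma_*|\alpha|$. Its points $\xi$ with $\xi_\beta\notin\frac12\mathbb Z$ for all roots $\beta$ not proportional to $\alpha$ form a dense subset. Their norms are dense in $[\sigma_*,\infty)$.

For such a $\xi$, choose $w$ with $\omega=w\xi/|\xi|\in\fa^+$. Then $w\alpha$ is a positive root. At $\sigma=-|\xi|$, the $w\alpha$-factor of $1/\bb(\sigma\omega)$ has a pole, and all other factors are finite and nonzero. Since $\omega=\omega(q)$ for some $q\in\partial\Mt$, both unboundedness statements follow.
\end{proof}

We can now prove Theorem~\ref{thm:main} for compactly supported distributions. The case $\re\sigma\geq0$, $\sigma\neq0$, was done in \S4. If $\re\sigma<0$ and $\sigma$ is not real, then $\sigma^2\in\cD$, and we use \eqref{eq:bessel} and \eqref{eq:hankel}. At $\sigma=0$ we use \eqref{eq:bessel} and $E_0=\frac14\pi^{-\nu/2}\Gamma(\nu/2-1)r^{2-\nu}$. For $f=\delta_o$ the boundary value is nonzero, because $\bb(\sigma\omega)$ is finite and nonzero for $\sigma\notin(-\infty,0)$.

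\section{Data of Schwartz type}

Fix a weight $\se=\varphi_0x^ae^{-\sigma/x}$ and put $\kappa=|\re\sigma|$. In a polar chart, call $\{\exp(Y)m\}$ the \emph{slice}.

\begin{prop}\label{prop:tame}
Let $u\in\se\,C^\infty(\Mt)$ be $K$-invariant, and let $D$ be a derivative in the coordinates $(m,\varrho)$ on the slice. There are $C$ and $N$ such that for all $h\in G$, with $T=1+r(ho)$,
\[
\Big|D\,\frac{u(h^{-1}z)}{\se(z)}\Big|\leq C\,T^Ne^{\kappa T}\,\frac{\varphi_0(h^{-1}z)}{\varphi_0(z)} .
\]
\end{prop}

\begin{proof}
Fix a point $z_0=h_0o$ of the slice. Here $h_0=\exp(Y^0)l$, and $l$ is the transvection of $M_I$ taking $o$ to $m(z_0)$. Write $h^{-1}h_0=k_1\exp(H^0)k_2$ with $H^0\in\overline{\fa^+}$. Then $|H^0-Y^0|\leq CT$.

\emph{Step 1.} For $j\notin I$, put $K_j=Z_K(\gamma_j)$. We claim that
\begin{equation}\label{eq:k2}
\dist(k_2,K_j)\leq Ce^{CT-Y^0_j}.
\end{equation}
This is a standard singular value estimate; compare \cite[Appendix~A]{BPS}. Let $\mathfrak n_j$ be the sum of the root spaces with $\alpha(\gamma_j)>0$. Let $e$ be a unit vector in its top exterior power, of weight $\Lambda$, and consider the $G$-module generated by $e$. We use the inner product for which $K$ is orthogonal and transvections through $o$ are symmetric.

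The line through $e$ is stabilized by the maximal parabolic subgroup with nilradical $\mathfrak n_j$, and its stabilizer in $K$ is $K_j$. So every weight in $e^\perp$ is $\Lambda-\alpha_j$ minus a sum of simple roots. The element $h_0$ preserves $e^\perp$ and has norm at most $Ce^{\Lambda(Y^0)-Y^0_j}$ there. For a unit vector $e'\perp e$, it follows that
\[
e^{\Lambda(H^0)}|\ip{k_2e'}e|\leq|h^{-1}h_0e'|\leq Ce^{CT+\Lambda(Y^0)-Y^0_j}.
\]
So $k_2^{-1}$ moves the line through $e$ by $O(e^{CT-Y_j^0})$. This proves \eqref{eq:k2}.

\emph{Step 2.} Consider functions defined on the slice near $z_0$ and depending on $(h,z_0)$. Call such a function \emph{tame} if it and each of its $(m,\varrho)$-derivatives is bounded at $z_0$ by $CT^N$, where $C,N$ may depend on the derivative but not on $(h,z_0)$. Tameness is preserved by sums and products, and by composition with a fixed smooth function when the values at $z_0$ stay in a compact set. It is also preserved by real powers and logarithms of functions that are at least $c/T$ at $z_0$.

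We use the following criterion. Suppose that a function and all its $(m,Y)$-derivatives are $O(1)$ at $z_0$, and that the derivatives containing $\partial/\partial Y_j$ are also $O(e^{CT-Y_j^0})$. Then the function is tame. To see this, note that the $1/Y_j$ are monomials in $\varrho$. A derivative in the variables $1/Y_j$ is a sum of $Y$-derivatives with monomial coefficients, in which $Y_j$ occurs only if $\partial/\partial Y_j$ does. Take the largest $Y_j^0$ that occurs, and use $(Y^0_j)^N\min(1,e^{CT-Y^0_j})=O(T^N)$.

\emph{Step 3.} For $z=\exp(Y)m$ near $z_0$, define $\bar n\in\bar N$ and $\beta\in\fa$ by
\[
k_2\exp(Y-Y^0)\,l^{-1}m=\bar n\exp(Y-Y^0+\beta)\,o .
\]
The pair $(\bar n,\beta)$ is a fixed smooth function of $(k_2,Y-Y^0,l^{-1}m)$, and is trivial at $z_0$. If $k_2\in K_j$, it does not depend on $Y_j$. Indeed, the Iwasawa decomposition then takes place in the centralizer of $\gamma_j$. By \eqref{eq:k2} and Step~2, $(\bar n,\beta)$ is tame.

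Put $z'=k_1^{-1}h^{-1}z$, so that $u(h^{-1}z)=u(z')$. Then
\[
z'=\big(e^{H^0}\bar ne^{-H^0}\big)\exp(H^0+Y-Y^0+\beta)\,o .
\]
Conjugation by $e^{H^0}$ is a contraction in exponential coordinates on $\bar N$. The functions $e^{-\alpha_j(H^0+Y-Y^0)}$ satisfy the criterion of Step~2, because $\alpha_j(H^0)\geq\max(0,\alpha_j(Y^0)-CT)$. Hence the coordinates of $z'$ in Oshima's chart are tame. At $z_0$ they lie in the compact set $\{1\}\times[0,1]^\ell$.

It follows that $\eta=\bH(z')-\bH(z)$ is tame, and that it is $O(T)$ at $z_0$. Since all $L_j\geq1$, the ratios $\theta_j$ in \eqref{eq:change} lie between $c/T$ and $CT$ at $z_0$. So do the ratios $\alpha(\bH(z'))/\alpha(\bH(z))$ and $|\bH(z')|/|\bH(z)|$. By \eqref{eq:change}, the functions $x_j(z')$, $x_{ij}(z')$ and $|\bH(z')|-|\bH(z)|$ are tame.

Consequently every smooth function on $\Mt$ becomes tame when evaluated at $z'$. This applies to $u/\se$. By Lemmas~\ref{lem:geom} and \ref{lem:phi0}, $\log(\se(z')/\se(z))$ is tame as well. Thus, at $z_0$,
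\[
|D(u(z')/\se(z))|\leq CT^N|\se(z')/\se(z)|\leq C'\,T^{N+|a|}e^{\kappa T}\varphi_0(z')/\varphi_0(z).\qedhere
\]
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
Let $f\in\cC_\kappa$. Take $a=(\nu-1)/2$ if $\sigma\neq0$, and $a=\nu-2$ if $\sigma=0$. By the case of $\delta_o$, we may write $G_\sigma=G'+u$. Both terms are $K$-invariant, $G'$ is integrable with compact support, and $u\in\se\,C^\infty(\Mt)$.

Convolution with $G'$ preserves $\cC_\kappa$. Elements of $\cC_\kappa$, divided by $\se$, are smooth on $\Mt$ and vanish to infinite order at the boundary. This is because $k$-derivatives are Killing fields, $(m,Y)$-derivatives are bounded by covariant derivatives, and passing to $\varrho$-derivatives costs only powers of $r$.

For the other term, with $z$ in the slice,
\[
\frac{(f*u)(kz)}{\se(kz)}=\int_Gf(kho)\,\frac{u(h^{-1}z)}{\se(z)}\,dh .
\]
Derivatives in $k$ fall on $f$, and the others are controlled by Proposition~\ref{prop:tame}. So every coordinate derivative is bounded, for $N$ as large as we like, by a constant times
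\[
\int_G\varphi_0(ho)\,T^{-N}\,\frac{\varphi_0(h^{-1}z)}{\varphi_0(z)}\,dh=\int_M\varphi_0^2\,(1+r)^{-N}.
\]
The equality is the mean value property of $\varphi_0$. By \eqref{eq:anker}, the right side is finite for $N>\nu$. Hence $(f*u)/\se$ is smooth on $\Mt$.

The same computation shows that the part of the integral with $T>T_0$ is $O(1/T_0)$, uniformly in $z$. We may therefore take the boundary value under the integral sign. This gives the stated multiple of $\cF_\sigma f$, and shows that the integral defining $\cF_\sigma f$ converges absolutely.
\end{proof}

\section{Perturbations}\label{sec:pert}

Let $\cQ=\sum_{j\leq2}a_j\cdot\nabla^j$. Assume that the tensors $a_j$ satisfy $\nabla^iVa_j=O(r^{-N})$ for all $i,N$ and all $V\in U(\mathfrak k)$, acting by Lie derivatives. For example, $\Delta+\cQ$ may be the Laplacian of a metric whose difference from the symmetric one decays in this way.

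Let $\kappa=\re\sigma\geq0$. Call $u$ \emph{outgoing} if it agrees outside a compact set with $R_\sigma f'$, where $f'\in L^2$ if $\kappa>0$, and $f'\in(1+r)^{-\nu-1}L^2$ if $\kappa=0$. For $\kappa>0$ this just means that $u$ is in $H^2$ near infinity.

\begin{thm}
Suppose that $u$ is outgoing, and that $(\Delta+\cQ-\lambda)u$ agrees outside a compact set with an element of $\cC_\kappa$. Then, outside a compact set, $u=R_\sigma f'$ for some $f'\in\cC_\kappa$. In particular, $u$ has the expansion of Theorem~\ref{thm:main}.
\end{thm}

\begin{proof}
Put $\mathcal H_\pm=(1+r)^{\mp(\nu+1)}e^{-\kappa r}L^2$. By Theorem~\ref{thm:main}, $|G_\sigma|\leq C\varphi_0e^{-\kappa r}$ for $r\geq1$. By the triangle inequality, the kernel of $R_\sigma:\mathcal H_+\to\mathcal H_-$, viewed on $L^2$, is dominated by convolution with $\psi=|G_\sigma|e^{\kappa r}(1+r)^{-\nu-1}$. Since $\int\psi\varphi_0<\infty$, Schur's test with the function $\varphi_0$ shows that this map is bounded. By local elliptic estimates, so are $\nabla R_\sigma$ and $\nabla^2R_\sigma$.

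Cut off $\cQ$ to a far neighbourhood of infinity, and $u$ to a still farther one. Then $\Delta+\cQ$ is uniformly elliptic, and $f=(\Delta+\cQ-\lambda)u$ lies in $\cC_\kappa\subset\mathcal H_+$. Also $\cQ R_\sigma$ has norm less than $1$ on $\mathcal H_+$, and on $L^2$ if $\kappa>0$.

We now have $u=R_\sigma f'$ everywhere, with $f'=(\Delta-\lambda)u$. This is because $R_\sigma(\Delta-\lambda)$ is the identity on compactly supported functions. The equation becomes $(1+\cQ R_\sigma)f'=f$, and the Neumann series gives $f'\in\mathcal H_+$.

The group $K$ acts unitarily on $\mathcal H_+$ and commutes with $R_\sigma$, and $k\mapsto k\cQ k^{-1}R_\sigma$ is smooth in operator norm. Hence $Vf'\in\mathcal H_+$ and $Vu\in\mathcal H_-$ for all $V\in U(\mathfrak k)$. Apply $V$ to the equation for $u$ and use uniform local elliptic estimates, with induction on the order of $V$. This gives $\nabla^jVu\in\mathcal H_-$ for all $j$ and $V$. Since $f'=f-\cQ u$, we conclude that
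\[
\nabla^jVf'\in(1+r)^{-N}e^{-\kappa r}L^2\qquad\text{for all }j,V,N.
\]

To obtain pointwise bounds, apply the Sobolev inequality on $K\times B(z,1)$ to $(k,z')\mapsto f'(kz')$. The tube $K\cdot B(z,1)$ has volume at least $ce^{2\rho(H(z))}$, so it contains at least $c'e^{2\rho(H(z))}$ disjoint $K$-translates of $B(z,1)$. Therefore $|\nabla^jVf'(z)|$ is at most $Ce^{-\rho(H(z))}$ times finitely many $L^2$ norms, over the tube, of such derivatives. By \eqref{eq:anker}, $f'\in\cC_\kappa$.
\end{proof}

\end{document}
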